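\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{coro*}{Corollary}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Fp{\mathbb{F}_p}
\def\H{\mathrm{H}}
\def\W{\mathrm{W}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\KMW{\mathrm{K}^{\mathrm{MW}}}
\def\eps{\varepsilon}

\begin{document}

\title{A Thom isomorphism for the unstable homology of special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an infinite field and let $m$ be an odd integer invertible in $F$. For $n$ even and $d<3n/2$, we prove that the part of $\H_d(\SL_n(F),\Z/m)$ on which a reflection acts by $-1$ is $\W(F)\otimes \H_{d-n}(\SL(F),\Z/m)$. We deduce Milnor's conjecture for $\SL_n(\R)$ at odd primes in degrees $d<3n/2$.
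\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By theorems of Nesterenko--Suslin and Totaro (\cite{NS}, \cite{Tot}), the Milnor $K$-theory of a field is both the diagonal of its motivic cohomology and the first obstruction to homological stability for its general linear groups. Each statement has a quadratic refinement. Calm\`es and Fasel identified Milnor--Witt $K$-theory with the diagonal of MW-motivic cohomology \cite{CF}. Hutchinson--Tao \cite{HT} and Schlichting \cite{Sch} identified $\KMW_n(F)$ with $\H_n(\SL_n(F),\SL_{n-1}(F))$.

After inverting $2$, the difference between Milnor--Witt and Milnor $K$-theory is the summand on which $\langle -1\rangle$ acts by $-1$. On the motivic side this summand is now understood in every bidegree: it is the Witt ring $\W(F)[1/2]$ on the diagonal and zero elsewhere (\cite{Bac}, \cite{BF}). On the homological side, $\langle -1\rangle$ acts through conjugation by a reflection, and we write $\H_d(\SL_n(F))^-$ for the corresponding summand. It vanishes for $n$ odd, and for $d\leq n$ it is determined by \cite{HT} and \cite{Sch}. Above degree $n$, the only computations we know of are in low rank (see e.g.\ \cite{Hut}) or rational ones for number fields \cite{BY}. In this article we compute it with finite coefficients for all infinite fields, up to degree $3n/2$.

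\begin{thm*}
Let $F$ be an infinite field, let $m$ be an odd integer invertible in $F$, and let $n\geq 2$ be even. Then the cap product with the Euler class
\[
\tau:\H_d(\SL_n(F),\Z/m)^-\to \W(F)\otimes \H_{d-n}(\SL(F),\Z/m)
\]
is an isomorphism for $d<3n/2$ and an epimorphism for $d=3n/2$.
\end{thm*}

These unstable groups are thus determined by the Witt ring and the algebraic $K$-theory space of $F$. For instance, $\H_{n+1}(\SL_n(F),\Z/m)^-=0$ for $n\geq 4$, and $\H_{n+2}(\SL_n(F),\Z/m)^-=\W(F)\otimes \mathrm{K}_2(F)/m$ for even $n\geq 6$.

The theorem applies to Milnor's conjecture \cite{Mil}, which predicts that a Lie group and its underlying discrete group have classifying spaces with the same mod $p$ homology. For $\SL_n(\R)$, this follows in degrees $d<n$ from Suslin's theorem \cite{Sus} and stability. For $\GL_n(\R)$ and $p$ odd, it follows in degrees $d<3n/2$ from the work of Galatius, Kupers and Randal-Williams \cite{GKRW}. Both arguments reduce to the stable group. For $n$ even, the conjecture for $\SL_n(\R)$ also involves the products of the Euler class with Pontryagin classes, which are not stable classes.

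\begin{coro*}
Let $p$ be an odd prime. Then $\H_d(B\SL_n(\R)^\delta,\Fp)\to \H_d(B\mathrm{SO}(n),\Fp)$ is an isomorphism for all $n\geq 1$ and all $d<3n/2$.
\end{coro*}

The proof has two steps. We first show that the minus part is periodic: multiplication by a class $e\in\H_2(\SL_2(F))$ is bijective in degrees $d<3n/2$ (Theorem \ref{thm:periodicity}). The input is the connectivity of a double bar construction, an idea due to \cite{GKRW}; the $E_\infty$-algebra of special linear groups and its relation to double Steinberg modules are studied in \cite{ACKSS}. Periodicity does not tell us what the periodic groups are. To compute them, we tensor the standard representation with the regular representation of $\Z/p$ and evaluate the result in two ways, once through a wreath product and once by splitting off the trivial summand. This device goes back to Steenrod, and was used by Quillen in complex cobordism \cite{Qui}. It needs an element of order $p$, so we obtain no rational statement. We also make no claim at the prime $2$ or about the optimality of the range.

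Section \ref{sec:twisted} sets up homology twisted by the determinant, proves the periodicity theorem and defines $\tau$. In Section \ref{sec:main}, we treat one ordering and one prime at a time, proving surjectivity and then injectivity. The theorem and its corollary are deduced at the end of that section.

\subsection*{Conventions}
We fix an infinite field $F$ and an odd integer $m$ invertible in $F$. We write $\GL_n=\GL_n(F)$ and $\SL_n=\SL_n(F)$, and regard these as discrete groups. Conjugation by a matrix of determinant $a$ induces an automorphism $\langle a\rangle$ of $\H_*(\SL_n)$. With any trivial coefficients, the maps $\H_j(\GL_n)\to \H_j(\GL)$ and $\H_j(\SL_n)\to\H_j(\SL)$ are bijective for $j<n$ (\cite{NS}, \cite{Sch}), and $F^\times$ acts trivially on $\H_*(\SL)$. A complex is \emph{$c$-connective} if its homology vanishes in degrees $<c$. Tensor products of complexes are derived, and modules over $E_\infty$-algebras are taken in the derived $\infty$-category.

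\section{Twisted homology}\label{sec:twisted}

Let $\Lambda$ be a commutative $\Z/m$-algebra with a homomorphism $F^\times\to\Lambda^\times$, $a\mapsto\langle a\rangle$, such that $\langle -1\rangle=-1$. We let $\GL_n$ act on $\Lambda$ through the determinant. We will use two examples. The first is $\Lambda^-=\Z/m[F^\times]/(1+\langle -1\rangle)$, for which Shapiro's lemma gives
\[
\H_*(\GL_n,\Lambda^-)=\H_*(\SL_n,\Z/m)^-\qquad(n\geq 1).
\]
The second, for $m=p$ prime, is the field $k=\Fp$ with the sign character $\chi:F^\times\to\{\pm1\}$ of an ordering of $F$. We denote it by $k_\chi$.

\begin{lem}\label{lem:odd}
Let $G\subset \GL_n$ be a block diagonal subgroup $\prod_i\GL_{n_i}$, with some $n_i$ odd. Then $\H_*(G,\Lambda)=0$.
\end{lem}

\begin{proof}
The scalar $-1$ in an odd block is central in $G$ and acts on $\Lambda$ by $-1$. Hence $-1=1$ on homology, and $2$ is invertible.
\end{proof}

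Set $\W_\Lambda=\W(F)\otimes_{\Z[F^\times]}\Lambda$. This is a quotient ring of $\Lambda$. It is $\W(F)/m$ in the first example and $k$ in the second.

\begin{lem}\label{lem:ranktwo}
We have $\H_d(\GL_2,\Lambda)=0$ for $d<2$, and $\H_2(\GL_2,\Lambda)$ is a free $\W_\Lambda$-module on a generator $e$ which is natural in $F$ and $\Lambda$.
\end{lem}

\begin{proof}
The group $\SL_2$ is perfect, and $\H_*(F^\times,\Lambda)=0$ by Lemma \ref{lem:odd}. The spectral sequence of the determinant then gives the vanishing, as well as
\[
\H_2(\GL_2,\Lambda)=\H_2(\SL_2,\Z)\otimes_{\Z[F^\times]}\Lambda .
\]
By the theorem of Matsumoto and Moore, in the form given in \cite[\S 5]{Sch}, the $\Z[F^\times]$-module $\H_2(\SL_2,\Z)$ is naturally isomorphic to $\KMW_2(F)$. The graded ring $\KMW_*(F)\otimes_{\Z[F^\times]}\Lambda$ is equal to $\W_\Lambda$ in degree $0$ (\cite[\S 3]{Mor}). In this ring $\eta[-1]=\langle-1\rangle-1=-2$, so $[-1]$ is invertible. We take $e=[-1][-1]$.
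\end{proof}

\subsection{The ring structure}

For a vector space $V$, let $L(V)$ be the free $\Lambda$-module of rank one associated with the $F^\times$-torsor of bases of $\det V$. On the groupoid of even-dimensional vector spaces with direct sum, the functor $L$ is symmetric monoidal, because exchanging two even-dimensional summands has determinant $1$. Its homotopy colimit is therefore a graded $E_\infty$-algebra over $\Lambda$,
\[
M=\bigoplus_{r\geq 0}M_r,\qquad M_r=\mathrm{C}_*(\GL_{2r},\Lambda),
\]
whose product is induced by block sum. We call $r$ the \emph{weight}; it introduces no signs. As $M_0=\Lambda$, the algebra is augmented. We may thus form the graded $E_\infty$-algebras $BM=\Lambda\otimes_M\Lambda$ and $B^2M=\Lambda\otimes_{BM}\Lambda$.

We will use the following standard d\'evissage. Let $P$ be a graded $M$-module in nonnegative weights, and let $Q_s$ be the weight $s$ part of $\Lambda\otimes_MP$. Then $P$ has a filtration, finite in each weight, with subquotients $M\otimes_\Lambda Q_s$. Indeed, if $s$ is the lowest weight of $P$, then $P_s=Q_s$ and the cone of $M\otimes_\Lambda P_s\to P$ lies in weights $>s$; one then iterates. In particular, $\Lambda\otimes_M(-)$ is conservative on such modules.

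\subsection{The bar constructions}

The next proposition is the twisted form of the vanishing theorem of \cite{GKRW}.

\begin{prop}\label{prop:double}
The complex $(B^2M)_r$ is $4r$-connective.
\end{prop}

\begin{proof}
Let $r\geq 1$ and $V=F^{2r}$. The algebra $B^2M$ is the realization of the bisimplicial object $(a,b)\mapsto M^{\otimes ab}$. In weight $r$, this object is the reduced twisted homotopy orbit complex
\[
\mathrm{C}_*\big(\GL(V),L(V)\otimes\tilde\Z[E_{a,b}]\big).
\]
Here $E_{a,b}$ consists of a base point and of the decompositions $V=\bigoplus_{i\leq a,\,j\leq b}V_{ij}$ into even-dimensional, possibly zero, subspaces. Inner faces add adjacent rows or columns. An outer face deletes the outer row or column if it is zero, and gives the base point otherwise.

Let $D_a$ consist of a base point and of the flags $0=V_0\subset\dots\subset V_a=V$, with the analogous faces. Filtering a decomposition by rows and by columns gives an equivariant bisimplicial map $E_{a,b}\to D_a\wedge D_b$. We claim that it induces an equivalence on twisted homotopy orbits in each bidegree.

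Any two flags have a common splitting $V=\bigoplus V_{ij}$, and the orbit of the pair is determined by the dimensions of the $V_{ij}$. Its stabilizer is $U\rtimes\prod\GL(V_{ij})$, where $U$ is an iterated extension of $F$-vector spaces and acts trivially on $L(V)$. Since $m$ is invertible in $F$, the group $U$ is $\Z/m$-acyclic. The orbits with all $\dim V_{ij}$ even are exactly those coming from $E_{a,b}$, and the others contribute nothing by Lemma \ref{lem:odd}. This proves the claim.

The realization of $D_\bullet$ is the double suspension of the Tits building of $V$, hence a wedge of spheres of dimension $2r$ by the Solomon--Tits theorem. So $|D_\bullet|\wedge|D_\bullet|$ is a wedge of spheres of dimension $4r$, and homotopy orbits preserve connectivity.
\end{proof}

\begin{lem}\label{lem:single}
For $r\geq 2$, the complex $(BM)_r$ is $(3r+1)$-connective.
\end{lem}

\begin{proof}
Write $A=BM$. By Lemma \ref{lem:ranktwo}, $A_1=M_1[1]$ is $3$-connective and $\H_3(A_1)$ is generated by one element $\bar e$. The algebra $\H_*(A)$ is graded commutative and $2$ is invertible, so $\bar e^2=0$.

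We argue by induction on $r\geq2$. Filtering the bar construction of $A$ by length gives a cofibre sequence
\[
A_r[1]\to (B^2M)_r\to T,
\]
where $T$ is built from the complexes $(A_{r_1}\otimes\dots\otimes A_{r_s})[s]$ with $s\geq 2$, $r_i\geq 1$ and $\sum r_i=r$. By induction, $T$ is $(3r+2)$-connective. Moreover $\H_{3r+2}(T)$ is zero if $r>2$, and is generated by $\bar e\otimes\bar e$ if $r=2$. Since $4r\geq 3r+2$, Proposition \ref{prop:double} shows that the boundary map $\H_{i+2}(T)\to\H_i(A_r)$ is onto for $i\leq 3r$. It sends $\bar e\otimes\bar e$ to $\pm\bar e^2=0$, and the lemma follows.
\end{proof}

\subsection{A periodicity theorem}

\begin{thm}\label{thm:periodicity}
Let $n\geq 0$ be even. The multiplication
\[
e\cdot:\H_d(\GL_n,\Lambda)\to\H_{d+2}(\GL_{n+2},\Lambda)
\]
is bijective for $d<3n/2$ and surjective for $d=3n/2$.
\end{thm}

\begin{proof}
Let $N$ be the cone of multiplication by $e$ on $M$, as a graded $M$-module. We have to show that $N_r$ is $3r$-connective for every $r$.

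We first check that $e$ acts by zero on $\H_*(N)$. Consider the composite
\[
N\to N\otimes_MN\to (N\otimes_MN)_{h\Sigma_2},
\]
where the first map is induced by $M\to N$. We have $\Lambda\otimes_MN=\Lambda\oplus\Lambda x$, with $x$ of weight $1$ and degree $3$. As $2$ is invertible and $x$ has odd degree, the symmetric square of this complex is free on $1\cdot 1$ and $1\cdot x$. The composite is thus an equivalence after applying $\Lambda\otimes_M(-)$, and hence is an equivalence. So $N\to N\otimes_MN$ is injective on homology. Its target is the cone of $e$ on $N$, which gives the assertion.

Now let $N_+$ be the part of $N$ of positive weight, that is, the fibre of $N\to\Lambda$. Let $Q_s$ be the weight $s$ part of $\Lambda\otimes_MN_+$. Then $Q_1=N_1$ is $3$-connective by Lemma \ref{lem:ranktwo}. For $s\geq 2$ we have $Q_s=(BM)_s[-1]$, because $\Lambda\otimes_MN$ lies in weights $0$ and $1$. By Lemma \ref{lem:single}, $Q_s$ is therefore $3s$-connective for all $s\geq 1$.

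We conclude by induction on $r$, starting from $N_0=\Lambda$. By d\'evissage, $(N\otimes_MN_+)_r$ has a finite filtration with subquotients $N_{r-s}\otimes_\Lambda Q_s$ for $1\leq s\leq r$. It is thus $3r$-connective. But $N\otimes_MN_+$ is the cone of $e$ on $N_+$, and $e$ acts by zero on $\H_*(N_+)\subset\H_*(N)$. So $\H_*(N_r)$ injects into the homology of $(N\otimes_MN_+)_r$.
\end{proof}

\begin{coro}\label{cor:bottom}
Let $n\geq 2$ be even. Then $\H_d(\GL_n,\Lambda)=0$ for $d<n$, and $\H_n(\GL_n,\Lambda)$ is a free $\W_\Lambda$-module on $e^{n/2}$. For $d<3n/2$, the action of $\Lambda$ on $\H_d(\GL_n,\Lambda)$ factors through $\W_\Lambda$.
\end{coro}

\begin{proof}
In degrees $d<3n/2$ every class is a multiple of $e$. The statements follow from this, Theorem \ref{thm:periodicity} and Lemma \ref{lem:ranktwo}, by induction on $n$.
\end{proof}

\subsection{The homomorphism}\label{sec:hom}

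Let $n\geq 2$ be even. By Corollary \ref{cor:bottom}, the summand $\mathrm{C}_*(\SL_n,\Z/m)^-$ of the chain complex of $\SL_n$ is $n$-connective, with lowest homology group $(\W(F)/m)\,e^{n/2}$. There is thus a unique class
\[
\eps_n\in\H^n(\SL_n,\W(F)/m)
\]
which is reversed by conjugation by a reflection and takes the value $w$ on $we^{n/2}$. We call it the \emph{Euler class}. It is $F^\times$-equivariant and compatible with reduction of $m$.

Let $X_F$ be the space of orderings of $F$. The total signature identifies $\W(F)[1/2]$ with the ring of locally constant functions $X_F\to\Z[1/2]$ (\cite[Chapter VIII]{Lam}). In particular, $\W(F)/m$ is flat over $\Z/m$. Capping with $\eps_n$ and stabilizing therefore gives a $\Z[F^\times]$-linear map
\[
\tau:\H_d(\SL_n,\Z/m)^-\to\W(F)\otimes\H_{d-n}(\SL,\Z/m).
\]
Similarly, if $m=p$ and $\chi$ is an ordering, there is a unique class $\eps_n^\chi\in\H^n(\GL_n,k_\chi)$ with value $1$ on $e^{n/2}$. It restricts on $\SL_n$ to the signature of $\eps_n$ at $\chi$, and it defines
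\[
\tau_\chi=\eps^\chi_n\cap(-):\H_d(\GL_n,k_\chi)\to\H_{d-n}(\GL_n,k).
\]

\begin{lem}\label{lem:whitney}
For $a$ and $b$ even, the class $\eps^\chi_{a+b}$ restricts to $\eps^\chi_a\times\eps^\chi_b$ on $\GL_a\times\GL_b$, and likewise for $\eps_{a+b}$ on $\SL_a\times\SL_b$. Consequently $\tau(e\cdot x)=\tau(x)$, and $\tau_\chi(e\cdot x)$ is the stabilization of $\tau_\chi(x)$.
\end{lem}

\begin{proof}
The twisted chain complex of $\GL_a\times\GL_b$ is $(a+b)$-connective, and the two classes agree on its lowest homology group. For $\SL_a\times\SL_b$, the same argument applies to the summand on which the reflections in both blocks act by $-1$. The last assertion follows because the Euler class takes the value $1$ on $e$.
\end{proof}

\section{Main theorem}\label{sec:main}

Until Section \ref{sec:proof}, we fix an odd prime $p$ and an ordering $\chi$ of $F$, so that $F$ has characteristic zero. We write $\eps_n$ for $\eps_n^\chi$. We also fix an even integer $n\geq 2$, and set
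\[
G=\GL_n,\qquad C=\Z/p,\qquad q=n(p-1).
\]
The regular representation of $C$ splits over $\Q$ as $1\oplus\rho$, where $\rho$ has even rank $p-1$ and trivial determinant. Define
\[
\psi:G\times C\to\GL_q,\qquad \psi(g,c)=g\otimes\rho(c).
\]
Its determinant $\det(g)^{p-1}$ is a square, so $\psi^*k_\chi=k$. Recall that any nonzero class of even degree in $\H^*(C,k)$ is a non-zero-divisor.

\begin{lem}\label{lem:nonzero}
The restriction of $\psi^*\eps_q$ to $C$ is nonzero.
\end{lem}

\begin{proof}
By Lemma \ref{lem:whitney}, this restriction is $\pm(\rho^*\eps_{p-1})^n$. Since $e$ is natural in the field, we may assume $F=\Q$. The topological Euler class of flat real bundles lies in $\H^{p-1}(\GL_{p-1}(\Q),k_\chi)$, which is spanned by $\eps_{p-1}$. It is nonzero on $\rho$, because $\rho\otimes\R$ is a sum of nontrivial plane rotations. Hence $\rho^*\eps_{p-1}\neq 0$.
\end{proof}

\subsection{Surjectivity}

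\begin{prop}\label{prop:surj}
For $j<n/2$, the map $\tau_\chi:\H_{n+j}(G,k_\chi)\to\H_j(G,k)$ is surjective.
\end{prop}

\begin{proof}
By Theorem \ref{thm:periodicity}, Lemma \ref{lem:whitney} and stability, it is equivalent to prove the statement in rank $q$. Dually, we must show that a class $\gamma\in\H^j(\GL_q,k)$ with $\eps_q\cup\gamma=0$ is zero.

In $\H^*(G\times C,k)=\H^*(G,k)\otimes\H^*(C,k)$, the component of $\psi^*\eps_q$ of $G$-degree zero is a non-zero-divisor, by Lemma \ref{lem:nonzero}. Filtering by $G$-degree, we see that $\psi^*\eps_q$ is a non-zero-divisor. So $\psi^*\gamma=0$. Restricting to $G$, we find that $\gamma$ vanishes on the image of the map induced by $g\mapsto g^{\oplus(p-1)}$.

In degree $j$, this map is the $(p-1)$-st convolution power of the identity of the connected commutative Hopf algebra $\H_*(\GL,k)$. That power is an algebra endomorphism which acts on indecomposables by $p-1\neq 0$. It is therefore surjective, and $\gamma=0$.
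\end{proof}

\subsection{Injectivity}

Let $w:G\wr C=G^p\rtimes C\to\GL_{np}$ be the embedding in which $C$ permutes the $p$ diagonal blocks cyclically. We also write $k_\chi$ for $w^*k_\chi$.

\begin{lem}\label{lem:wreath}
Let $j>0$, and suppose that $\tau_\chi$ is injective on $\H_d(G,k_\chi)$ for all $d<n+j$. Let $y\in\H_{np+j}(G\wr C,k_\chi)$. If $w^*\eps_{np}\cap y=0$ and the transfer of $y$ to $G^p$ vanishes, then $y=0$.
\end{lem}

\begin{proof}
Set $H=\H_*(G,k_\chi)$. The twisted chain complex of $G\wr C$ is the complex of homotopy orbits of $C$ acting on $\mathrm{C}_*(G,k_\chi)^{\otimes p}$. As $k$ is a field, the spectral sequence
\[
E^2_{a,b}=\H_a\big(C,(H^{\otimes p})_b\big)\Longrightarrow\H_{a+b}(G\wr C,k_\chi)
\]
degenerates, and so does its analogue with trivial coefficients \cite{Nak}. The cap product with $w^*\eps_{np}$ maps the first spectral sequence to the second. By Lemma \ref{lem:whitney}, it is induced on $E^2$ by $\tau_\chi^{\otimes p}$.

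Let $K$ be the kernel of $\tau_\chi$ on $H_{n+j}$, and choose a graded decomposition $H_{\leq n+j}=K\oplus H'$. Then $\tau_\chi$ has a graded left inverse on $H'$, so $\tau_\chi^{\otimes p}$ is a split injection of $k[C]$-modules on $H'^{\otimes p}$. Since $H$ vanishes below degree $n$, we have $(H^{\otimes p})_b=(H'^{\otimes p})_b$ for $b<np+j$. Since moreover $j>0$, we have
\[
(H^{\otimes p})_{np+j}=(H'^{\otimes p})_{np+j}\oplus K',\qquad
K'=\bigoplus_{i=1}^pH_n^{\otimes(i-1)}\otimes K\otimes H_n^{\otimes(p-i)}.
\]
The $k[C]$-module $K'$ is free and is killed by $\tau_\chi^{\otimes p}$.

In total degree $np+j$, the map of spectral sequences is thus injective on the columns $a>0$, and its kernel on the column $a=0$ is the space of coinvariants $K'_C$. It follows that $y$ is the image of some $y_0\in K'\subset\H_{np+j}(G^p,k_\chi)$. The transfer of $y$ is the norm $\sum_{c\in C}c\,y_0$. On a free module the norm is injective on coinvariants, so the class of $y_0$ in $K'_C$ is zero. Hence $y=0$.
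\end{proof}

\begin{prop}\label{prop:inj}
For $j<n/2$, the map $\tau_\chi:\H_{n+j}(G,k_\chi)\to\H_j(G,k)$ is injective.
\end{prop}

\begin{proof}
We argue by induction on $j$. The cases $j\leq 0$ follow from Corollary \ref{cor:bottom}. Let $j>0$, and let $x\in\H_{n+j}(G,k_\chi)$ satisfy $\tau_\chi(x)=0$. Choose a generator $u$ of $\H_q(C,k)$. Let
\[
\phi:G\times C\to\GL_{np}
\]
be the representation on $F^n\otimes F[C]$. We have $\phi^*k_\chi=k_\chi$ because $p$ is odd. We compute the class $z=\phi_*(x\times u)$ in two ways.

The splitting $F[C]=1\oplus\rho$ shows that $\phi$ is conjugate to the block sum of the projection to $G$ and of $\psi$. Consider the image of $x$ under the diagonal,
\[
\Delta_*x\in\H_*(G,k_\chi)\otimes\H_*(G,k).
\]
We have $(\tau_\chi\otimes 1)\Delta_*x=\Delta_*\tau_\chi(x)=0$. By induction, $\tau_\chi$ is injective in degrees $<n+j$, so $\Delta_*x=x\otimes 1$. Therefore $z=\pm x\cdot\psi_*(1\times u)$. The class $\psi_*(1\times u)$ lies in $\H_q(\GL_q,k_\chi)=k\,e^{q/2}$, and is nonzero by Lemma \ref{lem:nonzero}. Thus
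\begin{equation}\label{eq:first}
z=\lambda\, e^{q/2}\cdot x\qquad\text{for some }\lambda\in k^\times.
\end{equation}

On the other hand, $\phi=w\circ\delta$, where $\delta:G\times C\to G\wr C$ is the diagonal on $G$ and the identity on $C$. Set $y=\delta_*(x\times u)$, so that $z=w_*y$. By Lemma \ref{lem:whitney}, we have $\phi^*\eps_{np}=\pm(\eps_n\times1)\cup\psi^*\eps_q$. Hence
\[
w^*\eps_{np}\cap y=\pm\,\delta_*\big(\psi^*\eps_q\cap(\tau_\chi(x)\times u)\big)=0.
\]
Next, the covering $BG^p\to B(G\wr C)$ pulls back along $\delta$ to $BG\to B(G\times C)$. The transfer of $y$ to $G^p$ is thus the image of $x\times\mathrm{tr}(u)$, where $\mathrm{tr}$ is the transfer from $C$ to the trivial group. This vanishes because $q>0$. Lemma \ref{lem:wreath} now gives $y=0$, and so $z=0$.

By \eqref{eq:first}, we obtain $e^{q/2}\cdot x=0$. Since $n+j<3n/2$, Theorem \ref{thm:periodicity} implies $x=0$.
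\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

We return to an arbitrary infinite field $F$.

\begin{thm}\label{thm:main}
Let $n\geq 2$ be even. The homomorphism
\[
\tau:\H_d(\SL_n,\Z/m)^-\to\W(F)\otimes\H_{d-n}(\SL,\Z/m)
\]
is bijective for $d<3n/2$ and surjective for $d=3n/2$.
\end{thm}

\begin{proof}
The homomorphism $\tau$ comes from a map of complexes over $\Z/m$, and the theorem says that the cone of this map is $(3n/2+1)$-connective. The construction is compatible with reduction modulo each prime $p\mid m$, and $\Z/m$ is an iterated extension of the fields $\Fp$. We may therefore assume $m=p$.

By Theorem \ref{thm:periodicity} and Lemma \ref{lem:whitney}, surjectivity in degree $3n/2$ follows from bijectivity in rank $n+2$ and degree $3n/2+2$. It remains to treat $d=n+j$ with $j<n/2$. By the same two results we may increase $n$ while keeping $j$ fixed, and so assume that $p\nmid n$.

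By Corollary \ref{cor:bottom}, $\tau$ is a map of modules over $\W(F)/p$. This is the ring of locally constant functions $X_F\to k$, and its local rings are the quotients $k_\chi$ for $\chi\in X_F$. It thus suffices to prove that
\[
\bar\tau:\H_{n+j}(\SL_n,k)\otimes_{k[F^\times]}k_\chi\to\H_j(\SL,k)
\]
is bijective for each ordering $\chi$. If $F$ has no ordering, both sides of $\tau$ are zero.

Consider the homomorphism $\iota:F^\times\times\SL_n\to\GL_n$, $(a,g)\mapsto ag$. Its kernel $\mu_n(F)$ and its cokernel $F^\times/F^{\times n}$ are unions of finite groups of order prime to $p$. As $n$ is even, $\chi\circ\det$ is trivial on its image. So $\iota$ induces isomorphisms
\begin{align*}
\H_*(F^\times,k)\otimes\big(\H_*(\SL_n,k)\otimes_{k[F^\times]}k_\chi\big)&\simeq\H_*(\GL_n,k_\chi),\\
\H_*(F^\times,k)\otimes\H_*(\SL_n,k)_{F^\times}&\simeq\H_*(\GL_n,k).
\end{align*}
The second tensor factor in the first line vanishes below degree $n$. Hence $\iota^*\eps_n^\chi$ is pulled back from $\SL_n$, and $\tau_\chi$ acts as the identity on the factor $\H_*(F^\times,k)$. Moreover $\H_j(\SL_n,k)_{F^\times}=\H_j(\SL,k)$, since $j<n$. Therefore $\bar\tau$ is the direct summand of $\tau_\chi$ corresponding to $\H_0(F^\times,k)$. It is bijective by Propositions \ref{prop:surj} and \ref{prop:inj}.
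\end{proof}

\begin{coro}
Let $p$ be an odd prime. For $n\geq 1$ and $d<3n/2$, the natural map
\[
\H_d(B\SL_n(\R)^\delta,\Fp)\to\H_d(B\mathrm{SO}(n),\Fp)
\]
is an isomorphism.
\end{coro}

\begin{proof}
We take coefficients in $\Fp$ throughout. Suslin proved that $\H_*(\GL(\R))\to\H_*(B\mathrm{O})$ and $\H_*(\SL(\R))\to\H_*(B\mathrm{SO})$ are bijective \cite{Sus}. We split the map of the statement according to the action of a reflection.

Since $\R_{>0}$ is uniquely divisible, the invariant part is $\H_d(\GL_n(\R))\to\H_d(B\mathrm{O}(n))$. By \cite[\S 1.3]{GKRW}, if $F^\times\otimes\Z/p=0$ then $\H_d(\GL_s,\GL_{s-1})=0$ for $d<3s/2$. So the source is stable for $d<3n/2$. The target is stable for $d<2n+2$, and Suslin's theorem gives the result for the invariant part.

The minus parts vanish on both sides if $n$ is odd, so let $n$ be even. The minus part of $\H^*(B\mathrm{SO}(n))$ is the free module over $\Fp[p_1,\dots,p_{n/2}]$ on the topological Euler class. Capping with this class therefore gives
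\[
\H_d(B\mathrm{SO}(n))^-\simeq\H_{d-n}(B\mathrm{SO})\qquad(d<3n/2).
\]
By Corollary \ref{cor:bottom}, the pull-back of the topological Euler class to $\SL_n(\R)^\delta$ is a multiple of $\eps_n$. The multiple is nonzero, as one sees on the cyclic group of order $p$ acting by rotation on each of $n/2$ planes. Since $\W(\R)=\Z$, Theorem \ref{thm:main} identifies the minus part of our map, up to a unit, with Suslin's isomorphism $\H_{d-n}(\SL(\R))\to\H_{d-n}(B\mathrm{SO})$.
\end{proof}

\end{document}
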